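\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Sn}{\mathbf{S}_n}
\newcommand{\An}{\mathbf{A}_n}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cer}{\mathrm{Cer}}
\newcommand{\disc}{\mathrm{disc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}

\title{Superelliptic curves, Galois groups and Ceresa cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(x)$ be a polynomial of degree $n\ge 5$ over a field of characteristic zero, with Galois group $\Sn$ or $\An$. We prove that the Ceresa cycle of the curve $y^m=f(x)$ has infinite order modulo algebraic equivalence whenever $3$ divides $m$. We obtain the same conclusion when $m$ is divisible by any odd prime $p$ with $(n,p)\ne(5,5)$, provided that the discriminant of $f$ has a simple zero at a suitable place. In particular, the curves $y^3=x^n-x-1$ are explicit examples over $\Q$, of unbounded genus and with absolutely simple jacobian.
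\end{abstract}

\maketitle

\section{Introduction}

In what follows $K$ is a field of characteristic zero, $\bar K$ is an algebraic closure of $K$, and $\Gal(K)=\Gal(\bar K/K)$. The Galois group $\Gal(f)$ of a separable polynomial $f(x)\in K[x]$ of degree $n$ is viewed as a subgroup of the symmetric group $\Sn$. The alternating group is denoted by $\An$.

Let $C$ be a smooth projective connected curve of positive genus over $\bar K$. A base point embeds $C$ in its jacobian $J$. Let $C^-$ be the image of $C$ under $-1\colon J\to J$. The \emph{Ceresa cycle} $[C]-[C^-]$ is homologically trivial. Its class modulo algebraic equivalence does not depend on the base point, and we denote this class by $\Cer(C)$. It is zero when $C$ is hyperelliptic. Ceresa \cite{Ceresa} showed that it is nonzero for a very general complex curve of genus at least $3$. His theorem gives no information about an individual curve, and it is an old problem to recognize from the equation of $C$ that $\Cer(C)$ has infinite order.

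We study this problem for the smooth projective model $C_{f,m}$ of the curve
$$y^m=f(x).$$
When $3$ divides $m$, the Galois group of $f$ turns out to be enough.

\begin{thm}\label{main3}
Let $f(x)\in K[x]$ be a separable polynomial of degree $n\ge5$ with $\Gal(f)=\Sn$ or $\An$. If $3$ divides $m$, then $\Cer(C_{f,m})$ has infinite order.
\end{thm}

For the other odd primes we add one local condition.

\begin{defn}\label{node}
Let $p$ be an odd prime. We say that $f$ \emph{has a node away from $p$} if there is a discrete valuation $v\colon K^*\to\Z$ such that the coefficients of $f$ are $v$-integral, both $2p$ and the leading coefficient of $f$ are $v$-units, and $v(\disc f)=1$.
\end{defn}

\begin{thm}\label{mainp}
Let $f(x)\in K[x]$ be a separable polynomial of degree $n\ge5$ with $\Gal(f)=\Sn$. Let $p$ be an odd prime divisor of $m$ with $(n,p)\ne(5,5)$. If $f$ has a node away from $p$, then $\Cer(C_{f,m})$ has infinite order.
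\end{thm}

\begin{rem}
The first explicit curve with $\Cer(C)\neq0$ was the Fermat quartic (Harris \cite{Harris}), and Bloch \cite{Bloch} proved that its class has infinite order. Further curves of genus $3$ and Fermat curves are treated in \cite{BST,Otsubo}. Such examples propagate to their covers, whose jacobians are not simple. Hain and Matsumoto \cite{HM} relate the $\ell$-adic Ceresa class to the Galois action on the fundamental group.

More is known about the weaker property of having infinite order modulo \emph{rational} equivalence. See \cite{EM} for Fermat curves, \cite{GZ,KT} for the torsion locus in moduli, and \cite{ELS} for an algorithm that certifies one curve at a time. A generic Hodge group does not suffice, even for this weaker property, to make the Abel--Jacobi class nontorsion \cite{Family}. We know of no earlier criterion that uses only the Galois group of the defining polynomial.
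\end{rem}

\begin{exs}
\begin{enumerate}
\item The Galois group of $x^n-x-1$ over $\Q$ is $\Sn$ \cite[p.~42]{Serre}. Hence for every $n\ge5$ the Ceresa cycle of
$$y^3=x^n-x-1$$
has infinite order modulo algebraic equivalence. The jacobian of this curve is absolutely simple, by a theorem of Zarhin \cite[Theorem 1.1]{Zarhin}.
\item The discriminant of $x^6-x-1$ is $67\cdot743$, so this polynomial has a node away from every odd prime. Theorem \ref{mainp} therefore applies to $y^m=x^6-x-1$ for every $m$ that is not a power of $2$.
\end{enumerate}
\end{exs}

\begin{rem}
The bound $n\ge5$ in Theorem \ref{main3} is sharp: Laga and Shnidman \cite{LS} proved that $\Cer(C_{f,3})$ is torsion for every separable quartic $f$. We do not know whether the node is needed in Theorem \ref{mainp}, and we do not treat the exponents $m=4,8,16,\dots$.
\end{rem}

\begin{rem}
The proof compares two actions on the relative homology classes that bound the Ceresa cycle of $C_{f,p}$. A fixed point computation of Conner--Floyd type \cite{CF} shows that no such class with coefficients in $\F_p$ is invariant under the deck transformation (Section \ref{complex}). If the cycle were torsion, a large Galois action would produce an invariant class (Sections \ref{fields} and \ref{galois}). The use of irreducibility to pass from rational to algebraic equivalence goes back to Bloch \cite{Bloch}. We get irreducibility by reduction modulo $1-\zeta_p$, as Zarhin does in \cite{Zarhin}. Automorphisms have been used before to prove that Ceresa classes \emph{are} torsion \cite{BLLS,LS}.
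\end{rem}

\section{Complex jacobians}\label{complex}

In this section $p$ is an odd prime, $\zeta=e^{2\pi i/p}$, and $f(x)\in\C[x]$ is a separable polynomial of degree $n\ge3$ with $p\nmid n$. The curve $C=C_{f,p}$ has genus $g=(p-1)(n-1)/2$. The automorphism
$$\delta\colon(x,y)\mapsto(x,\zeta y)$$
generates a group $G$ of order $p$. Its fixed points are the unique point at infinity and the points $P_\alpha=(\alpha,0)$ with $f(\alpha)=0$. We embed $C$ in $J$ by sending the point at infinity to $0$. Then $G$ acts on $J$ and preserves both $C$ and $C^-$. Put
$$\lambda=1-\delta,\qquad \Lambda=H_1(J,\Z),\qquad H=\Lambda\otimes\Z_p,\qquad Y=C\cup C^-.$$
We need the following known facts; see \cite{PS} and \cite[Section 4]{Zarhin}.

\begin{lem}\label{known}
\begin{enumerate}
\item[(i)] We have $1+\delta+\dots+\delta^{p-1}=0$ on $J$, and $H$ is free of rank $n-1$ over $\OO=\Z_p[\delta]\cong\Z_p[\zeta]$.
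\item[(ii)] The kernel of $\lambda$ on $J$ is the $\F_p$-vector space generated by the $P_\alpha$ with the single relation $\sum_\alpha P_\alpha=0$.
\item[(iii)] For $1\le i\le p-1$, the eigenvalue $\zeta^{-i}$ of $\delta^*$ on the holomorphic $1$-forms of $J$ has multiplicity $\lfloor ni/p\rfloor$.
\end{enumerate}
\end{lem}

Let $a\in H^1(G,\F_p)$ be the homomorphism with $a(\delta)=1$. The map $\omega\mapsto\sum_{i=0}^{p-1}\omega(\delta^i,\delta)$ on $2$-cocycles induces an isomorphism $H^2(G,\F_p)\cong\F_p$. Let $b$ be the class corresponding to $1$. The product $ab$ generates $H^3(G,\F_p)$.

\begin{lem}\label{eta}
Let $u,w\colon\ker\lambda\to\F_p$ be linear forms. There is an equivariant cohomology class $\eta\in H^3_G(J,\F_p)$ such that $(-1)^*\eta=-\eta$ and the restriction of $\eta$ to each fixed point $P\in\ker\lambda$ is $u(P)w(P)^2\,ab$.
\end{lem}

\begin{proof}
The equivariant cohomology of $J$ is the cohomology of the group $\Pi=\Lambda\rtimes G$, and $-1$ acts on $\Pi$ by $(h,\gamma)\mapsto(-h,\gamma)$. Let $\tilde P$ be a lift of a fixed point $P$ to the universal cover of $J$. Its stabilizer in $\Pi$ is generated by $(h_P,\delta)$, where $h_P=\lambda\tilde P$. Restriction to $P$ is restriction to this subgroup. The map $P\mapsto h_P$ identifies $\ker\lambda$ with $\Lambda/\lambda\Lambda$, so we may view $u$ and $w$ as linear forms on $\Lambda/\lambda\Lambda$.

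The homomorphism $(h,\gamma)\mapsto u(h)$ is a class in $H^1(\Pi,\F_p)$. It changes sign under $-1$ and restricts to $u(P)a$ at $P$. It remains to find a class of degree $2$ that is fixed by $-1$ and restricts to $w(P)^2b$; we then take $\eta$ to be the product.

Lift $w$ to a $\delta$-equivariant homomorphism $\varphi\colon\Lambda\to\OO/p\OO$, using Lemma \ref{known}(i). The element
$$\epsilon=\sum_{k=1}^{p-1}k\delta^k=\frac{p}{\delta-1}$$
is nonzero in $\OO/p\OO$ and is killed by $\lambda$. Choose an $\F_p$-linear map $\ell\colon\OO/p\OO\to\F_p$ with $\ell(\epsilon)=-1$, and put
$$B(h,h')=\ell\bigl(\overline{\varphi(h)}\,\varphi(h')\bigr),$$
where the bar sends $\delta$ to $\delta^{-1}$. The bilinear form $B$ is $G$-invariant. It follows that
$$\omega\bigl((h,\gamma),(h',\gamma')\bigr)=B(h,\gamma h')$$
is a $2$-cocycle on $\Pi$, and it is fixed by $-1$. For $s=(h,\delta)$ we have $s^i=(h+\delta h+\dots+\delta^{i-1}h,\delta^i)$. Therefore
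$$\sum_{i=0}^{p-1}\omega(s^i,s)=\sum_{k=1}^{p-1}(p-k)B(h,\delta^kh)=-B(h,\epsilon h)=w(h)^2 .$$
So the class of $\omega$ restricts to $w(P)^2b$ at $P$.
\end{proof}

\begin{thm}\label{top}
No $\delta$-invariant class in $H_3(J,Y;\F_p)$ has boundary $[C]-[C^-]\in H_2(Y,\F_p)$.
\end{thm}

\begin{proof}
All coefficients are in $\F_p$. Let $\delta$ act on the closed unit disc $D\subset\C$ and on its boundary $S^1$ as multiplication by $\zeta$. For a $G$-space $X$ put $M_X=(X\times S^1)/G$. This is the mapping torus of a generator of $G$. In particular, $M_C$ is a closed oriented $3$-manifold. Put
$$z=[M_C]-(-1)_*[M_C]\in H_3(M_Y).$$

Suppose that $e\in H_3(J,Y)$ is invariant and has boundary $[C]-[C^-]$. By the Wang sequence of the pair $(J,Y)$, the class $e$ is the image of some $\tilde e\in H_4(M_J,M_Y)$. The Wang map $H_3(M_Y)\to H_2(Y)$ is injective because $H_3(Y)=0$. Up to sign, it sends both $\partial\tilde e$ and $z$ to $[C]-[C^-]$. Hence $z=\pm\partial\tilde e$, and $z$ maps to zero in $H_3(M_J)$.

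Let $\eta$ be as in Lemma \ref{eta}. It induces a class on $X/G$ for every free $G$-space $X$ with an equivariant map to $J$, and we denote all these classes by $\eta$. Since $\eta$ changes sign under $-1$,
\begin{equation}\label{zero}
0=\langle\eta,z\rangle=2\langle\eta,[M_C]\rangle .
\end{equation}

Now remove from $C\times D$ a small invariant open ball around each fixed point $(P,0)$. The group $G$ acts freely on what remains. The quotient is an oriented bordism from $M_C$ to a disjoint union of lens spaces $L_P$, one for each fixed point $P$ of $C$. On the sphere around $(P,0)$, the projection to $C\subset J$ is equivariantly homotopic to the constant map $P$. Consequently
$$\langle\eta,[M_C]\rangle=\sum_P u(P)w(P)^2\,\langle ab,[L_P]\rangle .$$
The point at infinity is $0\in J$ and contributes nothing. At every $P_\alpha$ the function $y$ is a local coordinate, so the local action of $G$ is the same at all these points. Thus $\langle ab,[L_{P_\alpha}]\rangle$ does not depend on $\alpha$. It is nonzero, since $H^3(G)\to H^3(L_{P_\alpha})$ is an isomorphism. So \eqref{zero} gives
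$$\sum_\alpha u(P_\alpha)w(P_\alpha)^2=0 .$$
By Lemma \ref{known}(ii) we may choose $u$ and $w$ to take the values $(1,-1,0,\dots,0)$ and $(1,0,-1,0,\dots,0)$ on the $P_\alpha$. The sum is then $1$, a contradiction.
\end{proof}

\section{Cycles and Galois actions}\label{fields}

We keep the notation of Section \ref{complex}. In this section and the next we also assume that $n\ge5$ and that $f(x)\in K[x]$, where $K\subset\bar K\subset\C$ and $\zeta\in K$. Then $H$ is the $p$-adic Tate module of $J$, and $\Gal(K)$ acts on it $\OO$-linearly.

Let $E$ be the field $\Q(\zeta)\otimes\Q_p$. We have
$$H\otimes_{\Z_p}E=\bigoplus_{i\in\F_p^*}H_{(i)},$$
where $\delta$ acts on $H_{(i)}$ as $\zeta^i$. By a \emph{type} we mean a multiset $\tau=\{i,j,k\}$ of elements of $\F_p^*$ with $i+j+k=0$. For a type $\tau$ put
$$W_\tau=H_{(i)}\wedge H_{(j)}\wedge H_{(k)}\subset{\textstyle\bigwedge^3}H\otimes E .$$
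The subspace of $\delta$-invariants in $\bigwedge^3H\otimes E$ is the direct sum of the $W_\tau$.

If $S$ is a smooth projective curve over $\bar K$, then a $2$-cycle $R$ on $S\times J$ induces a map $R_*\colon H_1(S,\Q)\to H_3(J,\Q)$. Let
$$N\subset H_3(J,\Q)={\textstyle\bigwedge^3}\Lambda\otimes\Q$$
be the sum of the images of all these maps. It is stable under the endomorphisms of $J$. Since $\Gal(K)$ permutes the pairs $(S,R)$, the space $N\otimes\Q_p$ is stable under $\Gal(K)$. Finally, $R^*$ has Hodge bidegree $(-1,-1)$, so every holomorphic $3$-form on $J$ vanishes on $N$.

\begin{lem}\label{coniveau}
Suppose that every $W_\tau$ is a simple $E[\Gal(K)]$-module. Then $N$ contains no nonzero $\delta$-invariant vector.
\end{lem}

\begin{proof}
For $Q\in\Z[t]$, the endomorphism $Q(\delta)$ of $J$ acts on $W_\tau$ as the scalar $Q(\zeta^i)Q(\zeta^j)Q(\zeta^k)$. Distinct types give distinct functions of $Q$. Hence $N^\delta\otimes E$ is the direct sum of its intersections with the $W_\tau$, and each intersection is $0$ or $W_\tau$.

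Suppose that $W_\tau\subset N\otimes E$. The space $N$ is defined over $\Q$, while $W_\tau$ is defined over $\Q(\zeta)$ and has the conjugates $W_{c\tau}$, $c\in\F_p^*$. So $N\otimes\C$ contains the complex form of every $W_{c\tau}$.

Let $h(i)$ be the multiplicity of $\zeta^i$ on the holomorphic $1$-forms. By Lemma \ref{known}(iii), for each $r\ge 1$ there are at most $rp/n$ elements $i\in\F_p^*$ with $h(i)<r$. Call $c$ \emph{bad} if some $i$ occurs in $\tau$ more than $h(ci)$ times. The multiplicities in $\tau$ add up to $3$, so the number of bad $c$ is at most
$$\frac{3p}{n}\le\frac{3p}{5}<p-1 .$$
Choose $c$ that is not bad. Then there are three linearly independent holomorphic $1$-forms with eigenvalues $\zeta^{ci},\zeta^{cj},\zeta^{ck}$. Their product does not vanish on $W_{c\tau}$, although it vanishes on $N$. This is a contradiction.
\end{proof}

\begin{thm}\label{criterion}
Suppose that the following two conditions hold.
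\begin{enumerate}
\item[(a)] Every alternating trilinear form on $H/pH$ that is invariant under $\Gal(K)$ and $\delta$ is zero.
\item[(b)] Every $W_\tau$ is a simple $E[\Gal(K)]$-module.
\end{enumerate}
Then $\Cer(C)$ has infinite order.
\end{thm}

\begin{proof}
Put
$$L=H^{2g-3}(J_{\bar K},\Z_p(g-1))=({\textstyle\bigwedge^3}H)(-1).$$
The Tate twist does not change which subspaces are Galois stable, and it is trivial modulo $p$ because $\zeta\in K$. The sequence of \'etale cohomology with supports in $Y$ gives an exact sequence
$$0\to L\to H^{2g-3}((J\smallsetminus Y)_{\bar K},\Z_p(g-1))\to H^{2g-2}_Y(J_{\bar K},\Z_p(g-1)).$$
By comparison and duality, it is $\delta$-equivariantly isomorphic to
$$0\to H_3(J,\Z_p)\to H_3(J,Y;\Z_p)\to H_2(Y,\Z_p).$$
The class $[C]-[C^-]$ lies in the image of the last map and is fixed by $\Gal(K)\times G$. Pulling back along this class, we obtain an extension
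$$0\to L\to\EE\to\Z_p\to0$$
of $\Gal(K)\times G$-modules. Its class in $H^1(\Gal(K),L\otimes\Q_p)$ is the $p$-adic Abel--Jacobi image of the Ceresa cycle. The Abel--Jacobi map factors through rational equivalence and commutes with correspondences; see \cite[\S9]{Jannsen}.

Assume that $\Cer(C)$ is torsion. Over some finite extension $K'/K$, a nonzero multiple of the Ceresa cycle is then rationally equivalent to a sum of cycles $R_*(s-s')$, where $(S,R)$ is as above and $s,s'$ are points of $S$. So over $K'$ the Abel--Jacobi class comes from the submodule $(N\otimes\Q_p)(-1)$. By (b) and Lemma \ref{coniveau}, the projection onto the $\delta$-invariants kills this submodule. Hence the extension
$$0\to(L\otimes\Q_p)^\delta\to(\EE\otimes\Q_p)^\delta\to\Q_p\to0$$
splits over $K'$. By averaging, it splits over $K$. We obtain an element $e\in\EE\otimes\Q_p$ that is fixed by $\Gal(K)\times G$ and maps to $1$.

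Let $r\ge0$ be minimal with $p^re\in\EE$. If $r>0$, then the image of $p^re$ in $\EE/p\EE$ is a nonzero invariant vector in $L/pL$. The Weil pairing identifies $L/pL$ with the space of alternating trilinear forms on $H/pH$, so this contradicts (a). Thus $e\in\EE$. The image of $e$ in $H_3(J,Y;\F_p)$ now contradicts Theorem \ref{top}.
\end{proof}

\section{Cyclic covers and permutation modules}\label{galois}

We now verify conditions (a) and (b). Let $V\subset\F_p^n$ be the $\Sn$-module of vectors whose coordinates add up to zero. Since $p\nmid n$, it is a complement to the constant vectors. Lemma \ref{known} gives isomorphisms of Galois modules
\begin{equation}\label{layers}
\lambda H/\lambda^2H\cong H/\lambda H\cong\ker\lambda\cong V,
\end{equation}
where $\Gal(K)$ acts on $V$ through $\Gal(f)$. The image of $H$ in $H_{(i)}$ is a Galois stable lattice with reduction $V$.

\begin{lem}\label{forms}
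An $\An$-invariant trilinear form on $V$ that is skew-symmetric in two of its arguments is zero.
\end{lem}

\begin{proof}
Let $T$ be skew-symmetric in its last two arguments. Extend it to $\F_p^n$ by means of the equivariant projection onto $V$. Since $n\ge5$, the group $\An$ is triply transitive, so the coefficient $T_{ijk}$ depends only on which of the indices coincide. By skew-symmetry it vanishes when $i,j,k$ are distinct and when $j=k$. Moreover $T_{iik}=-T_{iki}$. So $T(x,y,z)$ is a multiple of
$$\Bigl(\sum x_iy_i\Bigr)\Bigl(\sum z_i\Bigr)-\Bigl(\sum x_iz_i\Bigr)\Bigl(\sum y_i\Bigr),$$
which vanishes on $V$.
\end{proof}

\begin{lem}\label{hooks}
\begin{enumerate}
\item[(i)] The $\Sn$-modules $V$, $\bigwedge^2V$ and $\bigwedge^3V$ are absolutely simple.
\item[(ii)] If $p=3$, then $\bigwedge^3V$ is a simple $\F_3[\An]$-module.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is a case of Peel's theorem \cite{Peel}: in odd characteristic not dividing $n$, the hook representations $\bigwedge^rV$ of $\Sn$ are absolutely simple.

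For (ii), put $U=\bigwedge^3V$. By Clifford's theorem $U$ is a semisimple $\An$-module. It therefore suffices to show that
$$\End_{\An}(U)=\F_3\oplus\Hom_{\Sn}(U,U\otimes\mathrm{sgn})$$
is a field. The second summand has dimension at most $1$. A transposition has the eigenvalues $1$ and $-1$ on $U$ with multiplicities $\binom{n-2}{3}$ and $\binom{n-2}{2}$. These differ unless $n=7$, so the second summand vanishes for $n\ne7$.

For $n=7$ it is spanned by the Hodge star operator of the standard quadratic form on the six-dimensional space $V$. This form has determinant $7$, which is $1$ in $\F_3$, so the star operator on $\bigwedge^3V$ has square $-1$. The endomorphism algebra is then $\F_9$.
\end{proof}

\begin{lem}\label{reflection}
Suppose that $f$ has a node away from $p$. Then there are an element $\sigma\in\Gal(K)$, an integer $d$ prime to $p$, and a decomposition of $\OO$-modules $H=H'\oplus H''$ with $H''$ of rank one, such that
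$$\sigma|_{H'}=1,\qquad \sigma|_{H''}=-\delta^{d}.$$
The image of $\sigma$ in $\Gal(f)$ is a transposition.
\end{lem}

\begin{proof}
Extend the valuation $v$ of Definition \ref{node} to $\bar K$. Since $v(\disc f)=1$, the Sylvester matrix of $f$ and $f'$ has corank one modulo $v$. So the reduction of $f$ has one double root, and its other roots are simple. By Hensel's lemma, over the strict henselization of $K$ we have
$$f(x)=\bigl((x-c)^2-\pi\bigr)f_1(x),$$
where $v(\pi)=1$, the reduction of $f_1$ is separable, and $f_1(c)$ is a unit. Choose $s$ with $s^{2p}=\pi$. Let $\sigma$ be an element of the inertia group that multiplies $s$ by a primitive $2p$-th root of unity. It interchanges the roots $c\pm s^p$ and fixes the other roots.

The equation $y^p=f(x)$ reduces to a curve whose smooth model $C'$ is a cyclic cover of the line with $n$ branch points. Its genus is $(p-1)(n-2)/2$. After the substitution $x=c+s^px_1$, $y=s^2y_1$, the equation reduces instead to
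$$y_1^p=\overline{f_1(c)}\,(x_1^2-1),$$
whose smooth model $C''$ has genus $(p-1)/2$. Both genera are positive, so both curves occur as normalized components of the stable reduction of $C$. The two genera add up to $g$. Hence $J$ has potentially good reduction, and the special fibre is the product of the jacobians of $C'$ and $C''$. Let $H'$ and $H''$ be their Tate modules.

The inertia group acts on $H=H'\oplus H''$ through its action on the special fibre \cite[\S2]{ST}. The element $\sigma$ fixes the coordinates $x,y$, so it acts trivially on $C'$. On $C''$ it acts by $(x_1,y_1)\mapsto(-x_1,\zeta^dy_1)$ with $p\nmid d$. The involution $x_1\mapsto-x_1$ has rational quotient and therefore acts on $H''$ as $-1$.
\end{proof}

\begin{thm}\label{verify}
Suppose that $\Gal(f)\supset\An$. If $p\ge5$, suppose also that $f$ has a node away from $p$. Then conditions \textup{(a)} and \textup{(b)} of Theorem \ref{criterion} hold.
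\end{thm}

\begin{proof}
If $p\ge5$, we take $\sigma$, $d$, $H'$ and $H''$ from Lemma \ref{reflection}. In that case the conjugates of $\sigma$ generate a subgroup $\Gamma\subset\Gal(K)$ that maps onto $\Sn$.

\emph{Condition} (a). Let $T$ be an invariant alternating trilinear form on $H$ with values in $\F_p$. We first show that
\begin{equation}\label{square}
T(H,H,\lambda^2H)=0.
\end{equation}
For $p=3$ this holds because $\lambda^2H=3H$.

Let $p\ge5$. The group generated by $\sigma$ and $\delta$ contains the automorphisms $(1,-1)$ and $(\delta,1)$ of $H'\oplus H''$. Invariance under the first gives
$$T(H'',H',H')=T(H'',H'',H'')=0,$$
and invariance under the second gives $T(H'',H'',\lambda H')=0$. Together these yield $T(H'',\lambda H,\lambda H)=0$. The Galois conjugates of $H''$ span $H$, by the simplicity of $V$ and Nakayama's lemma. So $T(H,\lambda H,\lambda H)=0$. Expanding the identity $T(\delta x,\delta y,\delta z)=T(x,y,z)$ with $\delta=1-\lambda$, we now get
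$$T(\lambda x,y,z)+T(x,\lambda y,z)+T(x,y,\lambda z)=0 .$$
For $z\in\lambda H$ the first two terms vanish, which proves \eqref{square}.

Next we show, by descending induction on $r=3,2,1,0$, that $T$ vanishes whenever $r$ of its arguments lie in $\lambda H$. By \eqref{square}, the induction hypothesis and \eqref{layers}, the restriction of $T$ to $(\lambda H)^r\times H^{3-r}$ factors through an $\An$-invariant trilinear form on $V$. Two of the three arguments range over the same module, so this form is skew-symmetric in those two. It is zero by Lemma \ref{forms}. The case $r=0$ says that $T=0$.

\emph{Condition} (b). A representation is simple, or absolutely simple, if the reduction of a stable lattice has that property. For $p=3$ the types are $\{i,i,i\}$, and $W_\tau=\bigwedge^3H_{(i)}$ has a lattice with reduction $\bigwedge^3V$. So Lemma \ref{hooks}(ii) applies.

Let $p\ge5$. There is no type $\{i,i,i\}$, so $W_\tau$ has one of the forms
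$$H_{(i)}\otimes H_{(j)}\otimes H_{(k)}\quad(i,j,k\text{ distinct}),\qquad {\textstyle\bigwedge^2}H_{(i)}\otimes H_{(k)}\quad(k=-2i\ne i).$$
By Lemma \ref{hooks}(i), each tensor factor is an absolutely simple $\Gamma$-module. Put $\xi=\zeta^d$. On both $H_{(i)}$ and $\bigwedge^2H_{(i)}$ the element $\sigma$ is diagonalizable with eigenvalues $1$ and $-\xi^i$. Choose one eigenvalue from each factor and multiply. Since the entries of $\tau$ add up to zero, the resulting products are
$$1,\ -\xi^i,\ -\xi^j,\ -\xi^k,\ \xi^{-i},\ \xi^{-j},\ \xi^{-k},\ -1$$
in the first case, and $1,-\xi^i,-\xi^k,\xi^{-i}$ in the second. In each case they are pairwise distinct.

It follows that the operator which acts as $\sigma$ on one factor and as the identity on the others is a polynomial in $\sigma|_{W_\tau}$. The same holds for every conjugate of $\sigma$. By Burnside's theorem, the image of $E[\Gamma]$ in $\End_E(W_\tau)$ therefore contains the full endomorphism algebra of each factor. So it is all of $\End_E(W_\tau)$, and $W_\tau$ is simple.
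\end{proof}

\section{Superelliptic curves and their Ceresa cycles}

\begin{proof}[Proof of Theorems \ref{main3} and \ref{mainp}]
In the case of Theorem \ref{main3} put $p=3$. We reduce to the setting of Section \ref{fields} in four steps.

First, the map $(x,y)\mapsto(x,y^{m/p})$ is a covering $C_{f,m}\to C_{f,p}$ of degree $m/p$. The induced map of jacobians sends $\Cer(C_{f,m})$ to $(m/p)\,\Cer(C_{f,p})$. So we may assume that $m=p$.

Second, replace $K$ by the subfield generated by the coefficients of $f$. The group $\Gal(f)$ can only grow, and a valuation as in Definition \ref{node} restricts to a valuation with the same properties. By spreading out and specializing, algebraic triviality of a cycle is unaffected by an extension of algebraically closed fields. So we may assume that $\bar K\subset\C$.

Third, suppose that $p$ divides $n$. Our hypotheses then give $n\ge6$. Choose a root $\alpha$ of $f$ and put
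$$f_\alpha(x)=x^nf(\alpha+1/x)\in K(\alpha)[x].$$
This polynomial has degree $n-1\ge5$, and its Galois group over $K(\alpha)$ contains the alternating group of degree $n-1$. The standard substitution
$$(x,y)\mapsto\bigl((x-\alpha)^{-1},\,y(x-\alpha)^{-n/p}\bigr)$$
identifies $C_{f,p}$ with $C_{f_\alpha,p}$; compare \cite[Section 4]{Zarhin}. If $f$ has a node at $v$, take $\alpha$ in the strict henselization at $v$, reducing to a simple root. Then $v$ extends to $K(\alpha)$ without ramification. The leading coefficient $f'(\alpha)$ of $f_\alpha$ is a unit, and so is $\beta-\alpha$ for every other root $\beta$ of $f$. The roots of $f_\alpha$ are the numbers $1/(\beta-\alpha)$, so $v(\disc f_\alpha)=1$. Hence we may assume that $p\nmid n$.

Fourth, adjoin $\zeta$ to $K$. This extension is abelian and $\An$ is perfect, so $\Gal(f)$ still contains $\An$. The extension is unramified at any valuation for which $p$ is a unit, so a node away from $p$ is preserved.

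Theorems \ref{verify} and \ref{criterion} now show that $\Cer(C_{f,p})$ has infinite order.
\end{proof}

\begin{ex}
If $n\ge6$ is divisible by $3$, then $y^n=x^n-x-1$ is a smooth plane curve of degree $n$ over $\Q$. By Theorem \ref{main3}, its Ceresa cycle has infinite order modulo algebraic equivalence.
\end{ex}

\begin{ex}
Let $h(x)\in\C[x]$ have degree $n\ge6$ and $n-1$ distinct critical values. Let $k$ be the field generated by its coefficients and critical values, and let $z\in\C$ be transcendental over $k$. The polynomial $h(x)-z$ has Galois group $\Sn$ over $k(z)$ \cite[Theorem 4.4.5]{Serre}. Its discriminant has a simple zero at each critical value. By Theorem \ref{mainp}, the Ceresa cycle of $y^m=h(x)-z$ has infinite order modulo algebraic equivalence for every $m$ that is not a power of $2$.
\end{ex}

\end{document}
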